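\documentclass[twocolumn,amsmath,amssymb,nofootinbib]{revtex4}
\usepackage{bm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}

\title{Exactness of the cavity method for non-Hermitian sparse matrices with continuous weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral density of a non-Hermitian matrix with continuous random weights on an arbitrary graph is shown to obey a convex variational principle. Once the regularised determinant is minimised over imaginary gauge transformations, its error is a power of the regulator, uniformly in the size and shape of the graph. We deduce that the cavity equations of Rogers and P\'erez Castillo give the true limiting density whenever the weights are statistically reciprocal or homogeneous, or the graph is expanding. The proof covers both ensembles that those authors simulated, at every connectivity, as well as band matrices of fixed width and the Hatano--Nelson model in any dimension.
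\end{abstract}
\maketitle

The eigenvalues of large sparse non-Hermitian matrices govern stability and relaxation on directed networks, and much of what is known about them comes from the cavity method (see \cite{MNR} for a review). The method was brought to this problem by Rogers and P\'erez Castillo \cite{RP}, who found a closed recursion for the spectral density of a treelike matrix and tested it numerically. Their derivation leaves a gap. The recursion computes a determinant regularised by a parameter $\kappa>0$, and becomes accurate as the size $N$ grows at fixed $\kappa$, whereas the eigenvalues are found by sending $\kappa\to0$ first. Exchanging these limits is the central difficulty of non-Hermitian random matrix theory \cite{Girko,BC}, and it is not always permitted \cite{Sniady}.

When the connectivity diverges, the exchange is now well understood. Circular and elliptic laws hold for diluted matrices \cite{RT,CO}. Under conditions on the law of the entries, Han and Song \cite{HS} have extended them to doubly stochastic variance profiles whose largest variance vanishes arbitrarily slowly. At finite connectivity the limit is not universal, and progress has come model by model. Sah, Sahasrabudhe and Sawhney \cite{SSS} proved convergence for adjacency matrices of directed Poissonian graphs (see also \cite{CZ}), He and Huang \cite{HH} did so for random regular digraphs, and tridiagonal matrices were treated in \cite{GK}. None of these theorems covers the ensembles simulated in \cite{RP}, and we know of no earlier one for general graphs of finite connectivity.

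Here we let the graph be arbitrary and use the randomness of the weights. We first prove that the limits can be exchanged on every graph, provided that the determinant is minimised over diagonal similarity transformations (Theorem 1). We then give two conditions under which this minimisation can be dropped, so that the equations of \cite{RP} are exact as they stand (Theorem 2). No estimate of the least singular value is needed.

\textit{Preparation.--} Let $A$ be an $N\times N$ random matrix with eigenvalues $\lambda_i$ and spectral density $\varrho_A=N^{-1}\sum_i\delta_{\lambda_i}$. For $z\in\mathbb{C}$ put $M=z-A$ and
\begin{equation}
H=\begin{pmatrix}\kappa&iM\\ iM^\dagger&\kappa\end{pmatrix},\quad
F_\kappa=\log\det(MM^\dagger+\kappa^2).
\end{equation}
Thus $F_\kappa=\log\det H$ increases with $\kappa$, and $F_0=\log|\det M|^2$. Grouping the two indices that belong to each vertex, we regard $H$ as an array of $2\times2$ blocks $H_{ij}$ and write
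\begin{equation}
\sC_i=(H^{-1})_{ii}=\begin{pmatrix}a_i&i\overline{b}_i\\ ib_i&d_i\end{pmatrix}.
\end{equation}
Here $a_i$ and $d_i$ are the diagonal entries of $\kappa(MM^\dagger+\kappa^2)^{-1}$ and $\kappa(M^\dagger M+\kappa^2)^{-1}$. The regularised density is
\begin{equation}
\varrho_{A,\kappa}=\frac{\partial_{\overline z}\partial_zF_\kappa}{\pi N}=-\frac{1}{\pi N}\sum_i\partial_{\overline z}b_i,
\label{reg}
\end{equation}
and the middle expression equals $\varrho_A$ at $\kappa=0$.

We write $\|\cdot\|_2$ for the Frobenius norm, and assume the following, with $s\in(0,1]$ and $K\geq1$ independent of $N$.

(A1) The pairs $(A_{ij},A_{ji})$, $i\leq j$, are independent, and $\E\|A\|_2^2\leq KN$.

(A2) For each $v$, every function $q$ of row and column $v$ that is affine in $(A_{vj})_j$ and affine in $(A_{jv})_{j\neq v}$ is square integrable and obeys
\begin{equation}
\E|q|^{-s}\leq K(\E|q|^2)^{-s/2}.
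\label{anti}
\end{equation}

(A3) For almost every $z$, $\Gamma=\sup_NN^{-1}\sum_v\gamma_v^s$ is finite, where, with $Q$ ranging over deterministic matrices,
\begin{equation}
\gamma_v^{-2}=\inf_Q\E\Big|z-A_{vv}-\sum_{j,k\neq v}A_{vj}Q_{jk}A_{kv}\Big|^2.
\label{gamma}
\end{equation}

These conditions are verified below for Gaussian weights, random phases, weights of bounded density, and fixed weights with diagonal disorder. We consider only $z$ with $\Gamma<\infty$, and $C$ denotes constants independent of $N$ and $\kappa$.

By (A2), each entry is either almost surely zero or almost surely non-zero. The graph with an edge $i\to j$ whenever $i\neq j$ and $A_{ij}\neq0$ is therefore deterministic; random graphs will be handled by conditioning. Let $\partial i$ be the set of vertices joined to $i$ in either direction, and $k_i=|\partial i|$. Call a non-zero entry $A_{ij}$ \emph{$D$-bad} if $|A_{ij}|\notin[1/D,D]$ or $\max(k_i,k_j)>D$. The ensemble is \emph{sparse} if for each $\epsilon>0$ there is $D\geq1$ such that, for large $N$,
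\begin{equation}
\E\sum_{D\text{-bad}}(1+|A_{ij}|^2)\leq\epsilon N.
\label{sparse}
\end{equation}
Sparsity is assumed only where stated.

Inequality (\ref{anti}) passes to tensor products. Suppose that it holds, with constants $K_1$ and $K_2$, on two finite-dimensional spaces of functions of independent variables. Write an element of their product as $q=\sum_ke_kq_k$, with $e_k$ orthonormal in the first space. Then
\begin{equation}
\E|q|^{-s}\leq K_1\E\Big(\sum_k|q_k|^2\Big)^{-s/2}\leq\frac{K_1K_2}{(\E|q|^2)^{s/2}},
\label{tensor}
\end{equation}
by Jensen's inequality with weights $\E|q_k|^2/\E|q|^2$.

Our goal is to show that, for almost every $z$ and all $\zeta>0$,
\begin{equation}
\lim_{\kappa\to0}\limsup_{N\to\infty}\Prob(F_\kappa-F_0>\zeta N)=0.
\label{commute}
\end{equation}
To see why this suffices, note that for $\kappa\leq1$ the quantity $(F_\kappa-F_0)/N$ lies between zero and
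\[
\log\Big(1+\frac{\|M\|_2^2}{N}\Big)+\frac2N\sum_i\log_+\frac{1}{|z-\lambda_i|}.
\]
Its mean square, integrated over a compact set of $z$, is thus bounded, so it is uniformly integrable. Integrating by parts in (\ref{reg}), we find that (\ref{commute}) implies
\begin{equation}
\lim_{\kappa\to0}\limsup_{N\to\infty}\E\Big|\int f\,d\varrho_A-\int f\,d\varrho_{A,\kappa}\Big|=0
\label{dens}
\end{equation}
for every smooth $f$ of compact support.

\textit{A variational principle.--} Being treelike does not ensure (\ref{commute}). In the standard example, a directed path carrying random phases has all its eigenvalues at the origin, while closing it into a cycle moves them to the unit circle. No local recursion can distinguish the two. They do respond differently to the imaginary gauge transformations of Hatano and Nelson \cite{HN}, which can scale away every weight of the path, but not of the cycle.

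For a real diagonal matrix $\phi$, we therefore let $F_\kappa(\phi)$ be the value of $F_\kappa$ for $M_\phi=e^\phi Me^{-\phi}$, and define
\begin{equation}
\Phi_\kappa=\inf_\phi F_\kappa(\phi).
\end{equation}
Since $\det M_\phi=\det M$, we have $F_0\leq\Phi_\kappa\leq F_\kappa$. A related minimisation, over uniform fields, was proposed for clean lattices in \cite{WSW}.

For vertex sets with $|I|=|J|$, let $M(I,J)$ be the minor obtained by deleting rows $I$ and columns $J$. Put $M(S)=M(S,S)$ and $w(I,J)=\kappa^{2|I|}|M(I,J)|^2$. For diagonal matrices $x$ and $y$, the Cauchy--Binet formula gives
\begin{equation}
\begin{split}
p(x,y)&\equiv\det(MxM^\dagger+\kappa^2y)\\
&=\sum_{I,J}w(I,J)\prod_{j\notin J}x_j\prod_{i\in I}y_i.
\end{split}
\label{poly}
\end{equation}
With $t=e^{-2\phi}$ and $\phi(I)=\sum_{i\in I}\phi_i$, it follows that
\begin{equation}
e^{F_\kappa(\phi)}=\frac{p(t,t)}{\prod_it_i}=\sum_{I,J}w(I,J)e^{2\phi(J)-2\phi(I)}.
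\label{gibbs}
\end{equation}
In particular $F_\kappa(\phi)$ is convex, and comparing terms gives
\begin{equation}
F_\kappa(\phi)\geq F_{\kappa e^{-L}}\quad\text{if }\max\phi-\min\phi\leq L.
\label{osc}
\end{equation}

The terms with $I\neq J$ are the ones that the disorder cannot control. We now show that minimising over $\phi$ removes them, by a weighted form of Gurvits' capacity argument \cite{Gurvits} (see \cite{AO,SV} for versions with paired variables).

A real polynomial is \emph{stable} if it is identically zero, or has no zero at which all variables have positive imaginary part. Stability is preserved by differentiation, by giving a variable a real value, and by substituting for a variable a positive linear combination of variables \cite{Wagner}. Hence it is also preserved by directional derivatives with positive coefficients. The polynomial (\ref{poly}) is stable, because at such points $MxM^\dagger+\kappa^2y$ has positive definite imaginary part.

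Let $p$ be any stable polynomial in $n$ pairs $(x_i,y_i)$, affine in each variable and with non-negative coefficients. Define $\mathrm{cap}\,p=\inf_{t>0}p(t,t)/\prod_it_i$. The polynomial
\begin{equation}
p'=(\partial_{x_n}+\kappa^{-1}\partial_{y_n})\,p\,\big|_{x_n=y_n=0}
\end{equation}
is of the same kind, with $n-1$ pairs. Fix $x_i=y_i=t_i>0$ for $i<n$, so that
\[
p=p_{00}+p_{10}x_n+p_{01}y_n+p_{11}x_ny_n.
\]
For any $u>0$, substituting $x_n=ut_n$ and $y_n=t_n/u$ gives a stable polynomial in $t_n$, so $(up_{10}+p_{01}/u)^2\geq4p_{00}p_{11}$. Minimising over $u$ yields $p_{00}p_{11}\leq p_{10}p_{01}$. Consequently, at $x_n=y_n=t_n$,
\begin{equation}
\begin{split}
\inf_{t_n>0}\frac{p}{t_n}&=p_{10}+p_{01}+2\sqrt{p_{00}p_{11}}\\
&\leq(1+\kappa)(p_{10}+\kappa^{-1}p_{01}),
\end{split}
\end{equation}
which shows that $\mathrm{cap}\,p\leq(1+\kappa)\,\mathrm{cap}\,p'$.

Apply this $N$ times to (\ref{poly}). The surviving monomials contain exactly one of $x_i,y_i$ for each $i$, that is, they have $I=J$. We obtain, for every matrix $M$,
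\begin{equation}
e^{\Phi_\kappa}\leq(1+\kappa)^N\sum_S\kappa^{|S|}|M(S)|^2.
\label{principal}
\end{equation}

Principal minors can be bounded by fractional moments, as in the theory of localisation \cite{AM}. For $v\notin S$, the ratio $M(S)/M(S\cup v)$ is a Schur complement of the form appearing in (\ref{gamma}), with $Q$ independent of row and column $v$. By (A2) and induction on the size, all principal minors are almost surely non-zero. Moreover, the average of $|M(S\cup v)/M(S)|^s$ over row and column $v$ is at most $K\gamma_v^s$. Deleting the vertices of $S$ one by one, and averaging in the same order, gives
\begin{equation}
\E\,|M(S)/\det M|^s\leq\prod_{v\in S}K\gamma_v^s.
\label{frac}
\end{equation}
Jensen's inequality and the subadditivity of $u^{s/2}$ now yield
\[
\E\log\sum_S\kappa^{|S|}\Big|\frac{M(S)}{\det M}\Big|^2\leq\frac2s\sum_v\log(1+K\kappa^{s/2}\gamma_v^s).
\]
Together with (\ref{principal}), this proves our first main result.

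\medskip
\noindent\textbf{Theorem 1.} \emph{Under (A1)--(A3), on any graph and for all $N$ and $\kappa>0$,}
\begin{equation}
\frac1N\,\E\Big|\Phi_\kappa-\log|\det(z-A)|^2\Big|\leq\kappa+\frac{2K\Gamma}{s}\kappa^{s/2}.
\label{thm1}
\end{equation}
\medskip

When $\Gamma$ is locally integrable in $z$, as in all our examples, $\partial_{\overline z}\partial_z\Phi_\kappa/\pi N$ therefore reproduces $\varrho_A$ on smooth test functions with mean error $O(\kappa^{s/2})$, uniformly in $N$. For the directed path, $\Phi_\kappa=N\log(|z|^2+\kappa^2)$, which gives the correct answer. Theorem 1 also shows that (\ref{commute}) holds \emph{if and only if} it holds with $\Phi_\kappa$ in place of $F_0$. It remains to decide when a change of gauge gains nothing.

\textit{Balanced matrices.--} Consider the probability distribution $\mu_A(I,J)=w(I,J)e^{-F_\kappa}$. Differentiating (\ref{poly}) at $x=y=1$ shows that
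\begin{equation}
\mu_A(i\in I)=\kappa a_i,\qquad\mu_A(i\in J)=\kappa d_i.
\label{marg}
\end{equation}
By (\ref{gibbs}), an optimal gauge is thus one in which $a_i=d_i$ at every vertex. We call the ensemble \emph{balanced} if this holds on average over the weights: $\E a_i=\E d_i$ for all $i$, $z$ and $\kappa$.

There are two simple sufficient conditions. The first is that $A^T$ has the same law as $A$, since transposition exchanges $a_i$ and $d_i$. The second is that the law of $A$ is invariant under a transitive group of vertex permutations, since $\sum_ia_i=\sum_id_i$.

To exploit balance we need the minors to concentrate. Divide the entries into $N$ independent blocks, the $v$th consisting of the pairs $(A_{uv},A_{vu})$ with $u\leq v$. In each block, a minor $q$ is a function of the type allowed in (A2). By (\ref{tensor}), either $q=0$ almost surely, in which case we discard it, or $\log|q|$ is integrable.

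Let $\E_v$ average over block $v$, and put $X=\log(|q|^2/\E_v|q|^2)$. Then $\E_ve^X=1$ and $\E_ve^{-sX/2}\leq K$. Both tails of $X$ are thus exponential, and Taylor's formula gives
\[
\E_ve^{\beta(X-\E_vX)}\leq e^{C\beta^2},\qquad0\leq\beta\leq1/2.
\]
When the blocks are revealed in order, the $v$th martingale increment of $\log|q|^2$ is the average of $X-\E_vX$ over the later blocks. By Jensen's inequality it obeys the same bound. Hence $Y=\log w-\E\log w$ satisfies
\begin{equation}
\E e^{\beta Y(I,J)}\leq e^{C\beta^2N}.
\label{conc}
\end{equation}

Now let $\mu=\E\mu_A$. In a balanced ensemble, (\ref{marg}) shows that $\phi(J)-\phi(I)$ has zero mean under $\mu$, for every $\phi$. The logarithm of the sum (\ref{gibbs}) is at least any average of the logarithms of its terms, so
\begin{equation}
\Phi_\kappa\geq\sum_{I,J}\mu\log w.
\label{lower}
\end{equation}
On the other hand $F_\kappa=\sum\mu_A\log w+\Ent(\mu_A)$, where $\Ent$ is the Shannon entropy, and the Gibbs inequality states that
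\[
\beta\sum\mu_AY\leq\log\sum\mu e^{\beta Y}+\sum\mu_A\log\frac{\mu_A}{\mu}.
\]
By (\ref{conc}), the mean of the right-hand side is at most $C\beta^2N+\Ent(\mu)-\E\,\Ent(\mu_A)$. Using (\ref{lower}) and $\beta<1$, we obtain
\begin{equation}
\E(F_\kappa-\Phi_\kappa)\leq C\beta N+\Ent(\mu)/\beta.
\label{entropy}
\end{equation}

The entropy is small because $I$ and $J$ are. Let $\delta N$ be the mean of $|I|$ under $\mu$. Subadditivity and concavity give $\Ent(\mu)\leq2Nh(\delta)\leq CN\delta^{2/3}$, with $h$ the binary entropy. Also $2N\delta$ is the derivative of $\E F_\kappa$ with respect to $\log\kappa$, and it increases with $\kappa$. Therefore
\[
2N\delta\log(1/\kappa)\leq\E(F_1-F_0)\leq CN.
\]
Here $\E F_1$ is bounded above by (A1), and $\E F_0$ is bounded below by (\ref{frac}) with $S$ the whole vertex set.

Choosing $\beta=\delta^{1/3}/2$ in (\ref{entropy}) and adding (\ref{thm1}), we find that every balanced ensemble obeys
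\begin{equation}
\frac1N\E(F_\kappa-F_0)\leq\frac{C}{(\log1/\kappa)^{1/3}},\qquad\kappa\leq\frac12.
\label{bal}
\end{equation}
The constant depends only on $s$, $K$, $\Gamma$ and $|z|$. In particular, (\ref{commute}) holds.

\textit{Expanding graphs.--} On a directed graph balance usually fails, but a well connected graph does not tolerate large gauge fields. Fix $R\geq0$. Let $n^+(v)$ and $n^-(v)$ be the lengths, capped at $R$, of the longest directed walks starting and ending at $v$, and let $V_R$ be the set on which both equal $R$.

We call the graphs \emph{expanding} if for each $\epsilon>0$ there are $R$ and $\eta>0$ such that, for large $N$, every partition of $V_R$ into two sets of at least $\epsilon N$ vertices is crossed by at least $\eta N$ edges in each direction. Ordinary expanders qualify with $R=0$. Larger values of $R$ allow for dead ends.

We prove (\ref{commute}) for sparse expanding ensembles. Given $\zeta>0$, choose the following constants in order.
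\begin{enumerate}
\item $W$, so that $\Prob(\|M\|_2^2>WN)\leq\zeta$.
\item $\kappa<1$, so that the bound (\ref{thm1}) is at most $\zeta^2$.
\item $\epsilon$, so that $4\epsilon\log[1+W/(2\epsilon\kappa^2)]\leq\zeta$, and with it $R$ and $\eta$.
\item $D$, so that more than $\eta N/2$ entries are $D$-bad with probability at most $\zeta$.
\end{enumerate}
Let a superscript $\circ$ refer to the matrix in which all edges not contained in $V_R$ are deleted. It satisfies (A1)--(A3) with the same constants. By Theorem 1 and Markov's inequality, outside an event of probability $3\zeta$ we have $\|M\|_2^2\leq WN$, at most $\eta N/2$ bad entries, and
\begin{equation}
\Phi^\circ_\kappa\leq F^\circ_0+\zeta N.
\label{step0}
\end{equation}
The rest of the argument is deterministic.

First we show that useful gauges are mostly bounded. In computing $\Phi^\circ_\kappa$, we may assume that $\phi$ vanishes off $V_R$, has median zero on $V_R$, and satisfies
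\begin{equation}
F^\circ_\kappa(\phi)\leq F^\circ_\kappa\leq N\log(1+W).
\label{useful}
\end{equation}
Suppose that $\phi>L$ at more than $\epsilon N$ vertices. For each $t\in(0,L)$, expansion supplies $\eta N/2$ good edges $u\to v$ in $V_R$ with $\phi_u>t\geq\phi_v$. Integrating over $t$, the positive drops $\phi_u-\phi_v$ along good edges sum to at least $\eta NL/2$.

Say that $u\to v$ and $u'\to v'$ conflict if $M_{uv'}\neq0$ or $M_{u'v}\neq0$. A good edge conflicts with at most $2D(D+1)$ other good edges, so these edges fall into $2(D+1)^2$ classes free of conflicts. Take the class of largest total drop. Its tails and heads span a diagonal submatrix, and the corresponding term of (\ref{gibbs}) gives
\[
F^\circ_\kappa(\phi)\geq\frac{\eta NL}{2(D+1)^2}-2N\log\frac D\kappa.
\]
This contradicts (\ref{useful}) for a large enough $L$, independent of $N$, which we now fix. So $\phi>L$ at no more than $\epsilon N$ vertices, and likewise for $\phi<-L$.

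Next we remove the exceptional values. The polynomial $p(t,t)$ has the form $\det\sum_it_iB_i$ with positive semidefinite $B_i$. With $G=(\sum_it_iB_i)^{-1}$,
\[
\partial_{t_i}\partial_{t_j}\log p(t,t)=-\Tr(GB_iGB_j)\leq0.
\]
The mixed second derivatives of $F^\circ_\kappa(\phi)$ are thus non-positive, so this function is submodular:
\[
F^\circ_\kappa(\phi)+F^\circ_\kappa(\phi')\geq F^\circ_\kappa(\phi\vee\phi')+F^\circ_\kappa(\phi\wedge\phi'),
\]
where $\vee$ and $\wedge$ are the entrywise maximum and minimum. Let $\tilde\phi$ be $\phi$ clipped to $[-L,L]$. Apply the inequality to the pairs $(\phi,L)$ and $(\phi\wedge L,-L)$. Since constant gauges have no effect,
\[
F^\circ_\kappa(\phi)+2F^\circ_\kappa\geq F^\circ_\kappa(\tilde\phi)+F^\circ_\kappa(\phi\vee L)+F^\circ_\kappa(\phi\wedge-L).
\]
The last two gauges are constant outside $\epsilon N$ vertices, so each changes $M^\circ$ by a matrix of rank at most $2\epsilon N$. By interlacing of singular values and concavity of the logarithm, each lowers $F^\circ_\kappa$ by at most
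\[
2\epsilon N\log[1+W/(2\epsilon\kappa^2)]\leq\zeta N/2.
\]
Applying (\ref{osc}) to $\tilde\phi$ and minimising over $\phi$, we get
\begin{equation}
F^\circ_{\kappa_1}\leq\Phi^\circ_\kappa+\zeta N,\qquad\kappa_1=\kappa e^{-2L}.
\label{step2}
\end{equation}

Finally we restore the deleted edges, using the gauge $\psi=n^--n^+$, which vanishes on $V_R$. Along any edge $u\to v$ we have $n^-(v)\geq\min(R,n^-(u)+1)$ and $n^+(u)\geq\min(R,n^+(v)+1)$. Hence $\psi_v-\psi_u\geq1$ unless both ends lie in $V_R$, and so
\[
\|M_{\ell\psi}-M^\circ\|_2\leq e^{-\ell}\sqrt{WN}.
\]
Letting $\ell\to\infty$ shows that $F_0^\circ=F_0$.

The function $\log(t^2+\kappa_1^2)$ has slope at most $1/\kappa_1$, so $F_{\kappa_1}$ is Lipschitz in $\|\cdot\|_2$ with constant $\sqrt N/\kappa_1$. Choose $\ell\geq0$ with $e^{-\ell}\sqrt W\leq\zeta\kappa_1$, and put $\kappa_2=\kappa_1e^{-2R\ell}$. Then (\ref{osc}), (\ref{step2}) and (\ref{step0}) give
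\[
F_{\kappa_2}\leq F_{\kappa_1}(\ell\psi)\leq F^\circ_{\kappa_1}+\zeta N\leq F_0+3\zeta N.
\]
As $\kappa_2$ does not depend on $N$, this proves (\ref{commute}).

\textit{Treelike matrices.--} We can now return to the cavity method. Let $H_r$ be the restriction of $H$ to the ball of radius $r$ about $i$, with distances measured regardless of direction. Let $\sC_i^{[r]}$ be the block of $H_r^{-1}$ at $i$, with lower left entry $ib_i^{[r]}$. If the ball is a tree, Schur's formula shows that $\sC_i^{[r]}$ is found by iterating
\begin{equation}
\sC_i^{(j)}=\Big[H_{ii}-\sum_{\ell\in\partial i\setminus j}H_{i\ell}\,\sC_\ell^{(i)}H_{\ell i}\Big]^{-1}
\label{cavity}
\end{equation}
$r$ times from zero, and then evaluating the right-hand side with the sum over all of $\partial i$. These are the equations of \cite{RP}. Both $\sC_i^{[r]}$ and the output of the iteration have norm at most $1/\kappa$. They are therefore interchangeable below if the matrix is treelike, meaning that for each $r$ all but $o(N)$ of the balls are trees.

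At fixed $\kappa$ the problem is Hermitian, and locality follows by a familiar argument (compare \cite{BL}). Given $\epsilon\in(0,1)$, take $D$ from (\ref{sparse}) and form $H'$ by deleting the bad entries of $A$. This matrix is normal, with spectrum in a fixed segment of the line $\kappa+i\mathbb{R}$. Choose a polynomial $P$ with $|uP(u)-1|\leq\epsilon$ on that segment.

Let $e$ be one of the two basis vectors at $i$, and let $r>\deg P$. Then $H$ and $H_r$ act identically on $P(H')e$, so
\[
\|H^{-1}e-H_r^{-1}e\|\leq\frac2\kappa\|HP(H')e-e\|.
\]
We sum the squares over all $e$, and use
\[
\|HP(H')-1\|_2\leq\epsilon\sqrt{2N}+\frac2\kappa\|H-H'\|_2
\]
together with $\E\|H-H'\|_2^2\leq2\epsilon N$. Since $\epsilon$ is arbitrary,
\begin{equation}
\lim_{r\to\infty}\limsup_{N\to\infty}\frac1N\sum_i\E|b_i-b_i^{[r]}|=0.
\label{local}
\end{equation}

Suppose, in addition, that the weighted graphs \emph{converge locally}: for each $r$, the empirical distribution of rooted balls converges in probability to the law of the ball about the root $o$ of a random weighted graph. Since $b^{[r]}$ is bounded and continuous, $N^{-1}\sum_ib_i^{[r]}\to\E b_o^{[r]}$. Equations (\ref{reg}), (\ref{dens}) and (\ref{local}) then approximate $\int f\,d\varrho_A$ arbitrarily well by constants independent of $N$. These constants must be Cauchy, first in $r$ and then in $\kappa$. No mass escapes to infinity, because $\sum_i|\lambda_i|^2\leq\|A\|_2^2$. This completes the proof of our second main result.

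\medskip
\noindent\textbf{Theorem 2.} \emph{Let a sparse ensemble satisfy (A1)--(A3), and be either balanced or expanding. For smooth $f$ of compact support,}
\begin{equation}
\E\Big|\int f\,d\varrho_A-\frac1{\pi N}\sum_i\int b_i^{[r]}\,\partial_{\overline z}f\,d^2z\Big|\to0
\end{equation}
\emph{on taking upper limits as $N\to\infty$, $r\to\infty$ and $\kappa\to0$, in that order. If the weighted graphs converge locally, then $\varrho_A$ converges weakly in probability to the deterministic probability measure}
\begin{equation}
\rho=-\frac1\pi\lim_{\kappa\to0}\lim_{r\to\infty}\partial_{\overline z}\,\E b_o^{[r]},
\label{rho}
\end{equation}
\emph{the limits being distributional. For treelike matrices, $b^{[r]}$ is given by the cavity equations (\ref{cavity}).}
\medskip

In operator language, $\rho$ is the Brown measure of the limiting graph \cite{BC}.

\textit{Admissible weights.--} Given the independence in (A1), condition (A2) holds in the following two cases, with constants that do not depend on the graph.

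(a) Each pair $(A_{ij},A_{ji})$ has a log-concave law, possibly on a real affine subspace of $\mathbb{C}^2$. This includes real and complex Gaussian pairs with any correlation. The Carbery--Wright inequality \cite{CW} states that a real polynomial $q\neq0$ of degree at most two in a log-concave vector obeys $\Prob(q^2\leq t^2\E q^2)\leq Ct^{1/2}$, with $C$ universal. Applying it to whichever of the real and imaginary parts has the larger mean square gives (\ref{anti}) with $s=1/4$.

(b) $A_{ij}=m_{ij}+\sigma_{ij}\xi_{ij}$, where $m$ and $\sigma$ are deterministic, and the $\xi_{ij}$ are independent copies of a centred variable of unit variance with
\[
\sup_{u\in\mathbb{C}}\Prob(|\xi-u|\leq t)\leq K_0t^\alpha
\]
for some $\alpha>0$ and all $t$. This includes bounded densities on the line, the circle or the plane.

In case (b), by (\ref{tensor}), it suffices to treat $q=g_0+\sum_{j\geq1}g_j\xi_j$ with $\E|q|^2=1$. Let $g=(g_j)_{j\geq1}$ and $t\leq1/16$. If some $|g_j|\geq t^{1/2}$ with $j\geq1$, conditioning on the other variables gives $\Prob(|q|\leq t)\leq K_0t^{\alpha/2}$. If $\|g\|\leq t^{1/4}$, Chebyshev's inequality gives the bound $Ct^{1/2}$.

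In the remaining case we use the Kolmogorov--Rogozin inequality \cite{Rogozin}. It states that if independent real variables $X_j$ put mass at most $3/4$ on any interval of length $l_j\leq l$, then their sum puts mass at most $Cl(\sum_jl_j^2)^{-1/2}$ on any interval of length $l$. Fix $t_0\leq1$ with $K_0t_0^\alpha\leq1/2$. For each $j$, either the real or the imaginary part of $g_j\xi_j$ meets the hypothesis with $l_j=t_0|g_j|$, and one of these two choices accounts for at least half of $\|g\|^2$. Taking $l=t^{1/2}$ gives the bound $Ct^{1/4}$. Thus (\ref{anti}) holds for any $s<\min(\alpha/2,1/4)$.

Condition (A3) holds in each of the following situations. If the entries are independent and centred, the expression inside (\ref{gamma}) has mean $z$, so $\gamma_v\leq1/|z|$. If each $A_{vv}$ has variance at least $\sigma^2>0$, then $\gamma_v\leq1/\sigma$.

Lastly, let the diagonal vanish and each edge carry a copy of a fixed pair $(\xi,\xi')$, with $1,\xi,\xi',\xi\xi'$ linearly independent in $L^2$. Orthonormalise these four polynomials on each edge. The expression inside (\ref{gamma}) is then a combination of at most $(1+3k_v)^2$ orthonormal polynomials, each bounded at the origin, where the expression equals $z$. By the Cauchy--Schwarz inequality $\gamma_v\leq C(1+k_v)/|z|$, so a bounded mean degree suffices.

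\textit{The fully connected limit.--} As a check, we recover Girko's law. Take any undirected $c$-regular graphs, with $c\to\infty$ at any rate. Put $A_{ij}=\xi_{ij}/\sqrt c$ on each ordered pair of neighbours, with $\xi$ as in (b) and having all moments. The ensemble is balanced and $\gamma_v\leq1/|z|$. Since (\ref{bal}) does not use sparsity, (\ref{dens}) holds, as it does for the Ginibre ensemble.

Now expand the normalised trace of a word in $A$ and $A^\dagger$ over closed walks. By Wigner's counting argument its variance vanishes, and only walks that traverse a tree twice contribute to its limiting mean. A tree with $k$ edges has $Nc^k(1+O(1/c))$ embeddings, whatever the graph. The singular values of $M$, and hence $F_\kappa/N$, therefore have the same limit as in the Ginibre ensemble. By (\ref{dens}), $\varrho_A$ tends to the uniform law on the unit disk. This is the regime studied in \cite{HS}.

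\textit{Finite connectivity.--} For random graphs, it is enough that the hypotheses of Theorem 2 hold, for each $\epsilon$, with probability tending to one. Every subsequence then has a further subsequence along which they all hold almost surely. Poissonian graphs with the weights below are sparse in this sense, and converge locally to weighted Poisson trees. We begin with the two ensembles of \cite{RP}.

(i) Take an undirected Poissonian graph of mean degree $c>0$, with independent centred Gaussian weights of variance $1/c$ in the two directions of each edge. Given the graph, $A^T$ has the law of $A$. Theorem 2 applies, and the density converges to the cavity prediction. The same holds for reciprocal weights of any correlation $\tau\in(-1,1)$, and on any sparse, locally convergent, treelike sequence of undirected graphs, random or not.

(ii) Let each ordered pair be an edge with probability $c/N$, carrying a weight of modulus $1/\sqrt c$ and uniform random phase. This falls under (b), with $\gamma_v\leq1/|z|$. We show that the graph is expanding.

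Let $\theta=\theta(c)$ be the survival probability of a Poisson branching process of mean $c$. By local convergence we can fix $R$ so that, with high probability, each of the sets $\{n^\pm=R\}$ has fewer than $(\theta+\epsilon/4)N$ vertices. If $c\leq1$, then $\theta=0$ and there is no partition to check.

For $c>1$ we may take $\epsilon<\theta$, and choose $c'\in(1,c)$ with $\theta(c')>\theta-\epsilon/4$. Call a vertex a \emph{hub} if it is the midpoint of a directed path of length $2R$, reaches at least $(\theta-\epsilon/2)N$ vertices, and is reached from at least as many. We claim that at connectivity $c'$ a hub exists with probability at least $1-e^{-\omega N}$, for some $\omega>0$.

Following \cite{KS}, run a depth-first search, and fix $c''\in(1,c')$ and a small $u>0$. By Chernoff's bound, except with exponentially small probability, $\lceil c''uN\rceil$ vertices are visited before $uN^2$ pairs have been tested. At that moment every pair leading from a finished vertex to an unvisited one has been tested, so at most $uN/(1-c''u)+O(1)$ vertices are finished. The other visited vertices form a directed path. For small $u$, its length exceeds $2u'N$ for some $u'>0$.

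Next, as in \cite{Karp}, a given vertex reaches exactly $k$ vertices, itself included, with probability at most
\[
\Prob\big[\mathrm{Bin}\big(N-1,\,1-(1-c'/N)^k\big)=k-1\big].
\]
Since $1-e^{-c't}>t$ for $0<t<\theta(c')$, this is exponentially small for $u'\leq k/N\leq\theta-\epsilon/2$. The same holds with the edges reversed. By a union bound the midpoint of the path is a hub, which proves the claim.

Hubs survive the removal of a few edges, as does the undirected giant component \cite{LM}. Indeed, the graph at $c'$ is obtained from that at $c$ by deleting each edge with probability $1-c'/c$. The probability that some set of at most $\eta N$ deletions leaves no hub is therefore at most $e^{-\omega N}(1-c'/c)^{-\eta N}$, which tends to zero for small $\eta$.

Now split $V_R$ into sets $T$ and $T'$ of size at least $\epsilon N$, and suppose that fewer than $\eta N$ edges lead from $T$ to $T'$. Delete them and take a remaining hub. The vertices it reaches lie in $\{n^-=R\}$ and omit fewer than $3\epsilon N/4$ of that set, so they include a vertex of $T'$. Similarly, the hub is reached from $T$. But a walk between vertices of $V_R$ stays in $V_R$, so this walk from $T$ to $T'$ uses a deleted edge. The contradiction proves expansion, and the cavity prediction for (ii) is exact for every $c>0$.

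Theorem 2 has further immediate consequences. On a tree, phases can be removed by a diagonal unitary transformation. So every treelike expanding sequence of $d$-regular digraphs, $d\geq2$, with random phases obeys the oriented Kesten--McKay law, which is the Brown measure of the directed regular tree \cite{HL}.

Short loops are also allowed. A band matrix of fixed width with identically distributed entries of type (b) is balanced by transposition, so its density has a limit; the existence of this limit is raised as a question in \cite{Han}. The Hatano--Nelson model on a periodic lattice of any dimension, with on-site disorder of type (b) and any positive strength, is balanced by translation. Its density also converges to (\ref{rho}).

\textit{Conclusions.--} For matrices satisfying (A1)--(A3), the only obstruction to exchanging the limits $N\to\infty$ and $\kappa\to0$ is a change of imaginary gauge. Theorem 1 accounts for it on every graph, with an explicit error. Theorem 2 shows that it is absent in balanced and in expanding ensembles, and so turns the prediction of \cite{RP} into a theorem for a class much wider than the one tested there.

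Two limitations remain. The convergence is weak, so we make no claim about pointwise values of the density or about outliers. Some continuous randomness is also needed, in the weights or on the diagonal, so our results do not contain those of \cite{SSS,HH} on unweighted graphs. However, inequality (\ref{principal}) and the treatment of the gauge on expanding graphs are deterministic. For discrete weights on such graphs, the one missing ingredient is a substitute for the bound (\ref{frac}) on principal minors.

\end{document}
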